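\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\sO{\mathcal{O}}
\def\sA{\mathcal{A}}
\def\sF{\mathcal{F}}
\def\sG{\mathcal{G}}
\def\ad{\mathrm{ad}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\title[Invariance of logarithmic plurigenera]{Invariance of logarithmic plurigenera in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

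\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a log smooth projective pair of relative dimension $n$ over an unramified discrete valuation ring of characteristic $(0,p)$, where $p>n$.
We prove that the two fibers have the same logarithmic plurigenera in every degree if $\lfloor\Delta\rfloor$ supports an ample divisor.
The dimension is arbitrary, and nothing is assumed about the positivity of $K_X+\Delta$ or the existence of a minimal model.
The proof goes through an extension theorem: a pluri-adjoint section on a horizontal boundary divisor extends to $X$ as soon as it extends over the generic fiber.
In particular, extension theorems of Takayama and of Hacon and McKernan hold over the Witt vectors.
\end{abstract}

\maketitle

\section{Introduction}

The plurigenera are constant in a smooth projective family of complex varieties by a theorem of Siu (\cite{Siu98}, \cite{Siu02}), and so are the logarithmic plurigenera in a log smooth family (see \cite{HMX18}).
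These results rest on the extension of pluricanonical forms from a divisor, which is also the main tool in the construction of flips (\cite{HM10}).

In positive and mixed characteristic the plurigenera can jump (\cite{KU85}, \cite{Suh08}), even in all sufficiently divisible degrees (\cite{Bri20}, \cite{Kol22}).
The positive results known to us mostly concern low dimensions or families of good minimal models (\cite{EH21}, \cite{BBS21}, \cite{Bri22}).
Takamatsu and Yoshikawa \cite[Section 3.3]{TY23}, following Hacon and Witaszek \cite{HW23}, proved an extension theorem in every dimension for pairs $(X,S+A+B)$ with an ample divisor $A$ in the reduced boundary, and they used it to construct flips of arithmetic threefolds.
Their theorem requires the pair induced on $S$ to be globally $T$-regular.
This is a condition of Fano type, so it rarely holds when $S$ is the closed fiber of a family.
Here we remove it for log smooth pairs over an unramified base.

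We begin with the case where $S$ is the closed fiber.

\begin{thm}[Theorem \ref{thm:inv}]\label{intro:inv}
Let $V$ be the spectrum of a discrete valuation ring of characteristic $(0,p)$ with uniformizer $p$.
Let $(X,\Delta)$ be a log smooth projective pair over $V$ of relative dimension $n<p$, with closed fiber $X_s$ and generic fiber $X_\eta$.
Assume that $\lfloor\Delta\rfloor$ supports an effective ample divisor.
Then
\[
h^0(X_s,mK_{X_s}+\lfloor m\Delta_s\rfloor)=h^0(X_\eta,mK_{X_\eta}+\lfloor m\Delta_\eta\rfloor)
\quad\text{for every } m\geq1.
\]
The same holds after twisting by any nef line bundle on $X$.
\end{thm}

\noindent
The bound on $p$ depends neither on $m$ nor on the pair.
For $m=1$ the theorem follows from the logarithmic Kodaira vanishing theorem of \cite{DI87} and \cite{Har98}.
For $m\geq2$ that vanishing theorem does not apply, because $K_X+\Delta$ need not be nef.
We record three consequences.
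\begin{description}
\item[Affine varieties]
Every smooth affine variety over a number field has a simple normal crossing compactification whose boundary supports an ample divisor.
All its logarithmic plurigenera, and hence its logarithmic Kodaira dimension, are preserved at each unramified prime above $p>n$ where this polarized compactification has good reduction.
\item[Log canonical models]
The log canonical ring commutes with reduction modulo $p$.
If the closed fiber has a log canonical model, then so does $X$, and the latter model is a lift of the former (Corollary \ref{cor:ring}).
\item[Bases of higher dimension]
For such pairs, the logarithmic plurigenera are constant over any connected smooth $\Z[1/n!]$-scheme (Corollary \ref{cor:base}).
\end{description}

Theorem \ref{intro:inv} is deduced from the following result, in which $S$ is horizontal and $p$ is arbitrary.
Let $W$ be the ring of Witt vectors of an algebraically closed field of characteristic $p$, let $v$ be the valuation with $v(p)=1$, and put
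\[
\theta_d:=\frac{d}{p-1}+v(d!).
\]

\begin{thm}[Theorem \ref{thm:ext}]\label{intro:ext}
Let $(X,S+B)$ be a log smooth projective pair over $W$ of relative dimension $n$, where $S$ is a prime divisor and $\lfloor B\rfloor=0$.
Let $L$ be a line bundle with $L\sim_\Q m(K_X+S+B+A)$ for a rational number $m\geq1$ and an ample $\Q$-divisor $A$.
If $h\in H^0(S,L)$ extends to $X_\eta$, then $p^{\lfloor\theta_{n-1}\rfloor}h$ extends to $X$.
In particular, if $p>n$, then $h$ extends to $X$.
\end{thm}

\noindent
Thus, for $p>n$, extension theorems in characteristic zero for such bundles hold integrally (see Corollary \ref{cor:takayama}).

We explain the proofs.
By Bhatt's vanishing theorem \cite{Bha20}, the sections in the module $T^0$ of \cite{TY23}, called $\mathbf{B}^0$ in \cite{BMP23}, extend from $S$ to $X$.
The difficulty is to show that a given section lies in this module.
We do this by Hodge--Tate theory on $S$.
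The essential feature of the next theorem is that the divisor of $h$ may be arbitrarily singular.

\begin{thm}[Theorem \ref{thm:stable}]\label{intro:stable}
Let $(S,B)$ be a log smooth projective pair over $W$ of relative dimension $d$ with $\lfloor B\rfloor=0$, and let $h$ be a non-zero section of a line bundle $L$.
Let $0\leq c\leq1$.
Assume that $c$ and the coefficients of $B$ lie in $\Z_{(p)}$ and that $L-(K_S+B+c\dv(h))$ is ample.
Then for every rational $\gamma\geq0$ we have
\[
p^{\lfloor\theta_d+\gamma\rfloor}h\in T^0(S,B+c\dv(h)+\gamma\dv(p);L).
\]
\end{thm}

\noindent
An extension of $p^\alpha h$ produces a boundary of this shape with $\gamma=c\alpha$, where $c$ is close to $1-1/m$.
Used directly, this gives a condition on $p$ that grows with $m$.
We therefore first make $\gamma$ arbitrarily small, by an iteration over ramified extensions of $W$.
The iteration adapts the tower of P\u{a}un \cite{Pau07} and the contraction argument of Berndtsson and P\u{a}un \cite{BP12}.
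Finally, Theorem \ref{intro:inv} follows by a descending induction along the ample boundary, an idea taken from \cite{HW23} and \cite{TY23}.

The use of constructible sheaves on the generic fiber to control finite covers comes from \cite{Bha20} and \cite{BMP24}, which rely on work of Bhatt and Lurie.
The class in Section \ref{ss:HT} is the Faltings extension, constructed as in \cite[Section 8.2]{BMS18}.
For Fano hypersurfaces over an unramified base, Yoshikawa \cite{Yos26} recently proved global $+$-regularity under a similar bound on $p$.

\begin{rmk}
We do not treat the ordinary plurigenera, that is, the case $\Delta=0$, and we do not construct flips or minimal models.
Theorem \ref{intro:inv} is false as stated if the condition on $\lfloor\Delta\rfloor$ is simply dropped.
Indeed, take the quotient of a smooth complete intersection surface over $W$ by a free action of $\Z/p$.
Then $H^1(\sO)$ is zero on the generic fiber and non-zero on the closed fiber, so the geometric genus jumps.
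\end{rmk}

\section{Preliminaries}

\subsection{Notations}
The following conventions are in force throughout.
\begin{itemize}
\item $k$ is an algebraically closed field of characteristic $p>0$ and $W=W(k)$.
We write $C$ for the completion of an algebraic closure of $W[1/p]$.
For rational $\gamma\geq0$, the symbol $p^\gamma$ denotes any element of valuation $\gamma$ that is algebraic over $W$.
\item A \emph{coefficient ring} is the ring of integers $R$ of a finite extension of $W[1/p]$ in $C$.
\item A \emph{log smooth pair} $(X,\Delta)$ over a scheme $Z$ consists of a smooth projective $Z$-scheme $X$ and a $\Q$-divisor $\Delta=\sum\delta_iD_i$ with $0\leq\delta_i\leq1$, where $\sum D_i$ is a relative simple normal crossing divisor.
Over $W$ we take $X$ and the $D_i$ to be connected, so they remain integral over every coefficient ring.
The canonical sheaf $\omega_X=\sO_X(K_X)$ is always relative to the base.
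\item We use both additive and multiplicative notation for line bundles, and we often omit pullbacks.
\item $Y^+$ is an absolute integral closure of an integral scheme $Y$.
A $\Q$-Cartier divisor $D$ on a normal scheme $Y$ becomes Cartier on a finite cover, so it defines a line bundle $\sO_{Y^+}(D)$.
\item $H^i_p$ denotes cohomology with support in the closed fiber.
If $Y$ is flat and projective over $W$ of relative dimension $d$ and $M$ is a line bundle, then $H^{d+1}(Y,M)=0$, and hence
\begin{equation}\label{eq:top}
H^{d+1}_p(Y,M)=H^d(Y,M)\otimes_W W[1/p]/W.
\end{equation}
\item If $Y$ is smooth and projective over $R$ of relative dimension $d$, then duality gives perfect pairings
\[
\langle\ ,\ \rangle\colon H^i(Y,\omega_Y\otimes M)\times H^{d+1-i}_p(Y,M^{-1})\to R[1/p]/R.
\]
They are induced by the trace $\Tr\colon H^d(Y,\omega_Y)\to R$.
Pullback of forms by a finite surjective morphism of such schemes multiplies $\Tr$ by the degree.
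\end{itemize}

\subsection{Tame covers}
We need Kawamata's covering trick over $W$ (cf.\,\cite[3.19]{EV92}).

\begin{lem}\label{lem:cover}
Let $(S,B)$ be a log smooth pair over $W$ with $\lfloor B\rfloor=0$ and coefficients in $\Z_{(p)}$.
Then there is a finite surjective morphism $\tau\colon T\to S$ of degree prime to $p$ such that $T$ is connected and smooth over $W$, the divisor $\tau^*B$ is integral, and $\tau^*\omega_S\to\omega_T$ factors through $\omega_T(-\tau^*B)$.
\end{lem}

\begin{proof}
Let $d$ be the relative dimension, let $B_j$ be the components of $B$, and choose $r$ prime to $p$ with $rB$ integral.
Let $H$ be sufficiently ample.
By Bertini's theorem on the closed fiber and Serre vanishing, there are $H_{j1},\dots,H_{jd}\in|rH-B_j|$ such that $\sum B_j+\sum H_{ji}$ is a relative simple normal crossing divisor.
Let $T$ be the normalization of $S$ in the field generated by $r$-th roots of rational functions with divisors $B_j+H_{ji}-rH$.
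Its degree is prime to $p$, since $\mu_r\subset W$.

A point of $B_j$ misses some $H_{ji}$.
Hence $T$ is obtained \'etale locally by adjoining $r$-th roots of the equations of those $B_j$ and $H_{ji}$ that pass through the point.
These equations are part of a coordinate system over $W$, so $T$ is smooth.
The ramification divisor is at least $(1-\frac1r)\sum\tau^*B_j\geq\tau^*B$.
\end{proof}

\subsection{Stable sections}
We use the module $T^0$ in its dual form.

\begin{defn}
Let $Y$ be a connected smooth projective $R$-scheme of relative dimension $d$, let $M$ be a line bundle, and let $D$ be an effective $\Q$-divisor.
We define $T^0(Y,D;\omega_Y\otimes M)\subset H^0(Y,\omega_Y\otimes M)$ to be the annihilator of
\[
\ker\bigl(H^{d+1}_p(Y,M^{-1})\to H^{d+1}_p(Y^+,M^{-1}(D))\bigr).
\]
\end{defn}

If $f$ is a non-zero section of a line bundle $F$, then multiplication by $f$ identifies $M^{-1}\otimes F^{-1}(D+\dv(f))$ with $M^{-1}(D)$.
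Therefore, for every line bundle $L$,
\begin{equation}\label{eq:mult}
f\cdot T^0(Y,D;L)\subset T^0(Y,D+\dv(f);L\otimes F).
\end{equation}

\begin{thm}[\cite{Bha20}, {\cite[Theorems C and D]{BMP23}}]\label{thm:bhatt}
Let $Y$ be an integral, flat and projective $R$-scheme.
\begin{enumerate}
\item If $M$ is a semiample and big line bundle, then $H^i_p(Y^+,M^{-1})=0$ for $i<\dim Y$.
\item If $Y$ is smooth over $R$ and $Q$ is an ample line bundle, then for $l\gg0$ every section of $\omega_Y\otimes Q^l$ is a trace from every finite normal cover of $Y$.
In particular, $T^0(Y,0;\omega_Y\otimes Q^l)=H^0(Y,\omega_Y\otimes Q^l)$.
\end{enumerate}
\end{thm}

In the rest of this subsection, $(X,S+B)$ is a log smooth pair over $W$ of relative dimension $n$, where $S$ is a prime divisor and $\lfloor B\rfloor=0$.
We put $B_S:=B|_S$.
The next proposition is a version for linear systems of the lifting theorems in \cite{TY23} and \cite{BMP23}.

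\begin{prop}\label{prop:lift}
Let $R\subset R'$ be coefficient rings, let $L,F_1,\dots,F_l$ be line bundles on $X$, and let $c_1,\dots,c_l$ be positive rational numbers.
Let $\mathfrak b_i$ be the base ideal of a submodule of $H^0(X_{R'},F_i)$, and let $D$ be a $\Q$-divisor on $S_R$.
Assume the following.
\begin{enumerate}
\item $L-(K_X+S+B)-\sum c_iF_i$ is ample.
\item $\mathfrak b_i\cdot\sO_{S_{R'}}=\sO_{S_{R'}}(-G_i)$ for an effective Cartier divisor $G_i$.
\item $D\geq B_S+\sum c_iG_i$ on $S_{R'}$.
\end{enumerate}
Then every element of $T^0(S_R,D;L)$ extends to $X_R$.
\end{prop}

\begin{proof}
Put $M:=L-K_X-S$.
Let $Y$ be the normalized blow-up of $X_{R'}$ along $\prod\mathfrak b_i$.
Write $\mathfrak b_i\sO_Y=\sO_Y(-E_i)$, and let $\Gamma$ be the sum of $\sum c_iE_i$ and the pullback of $B$.
Each $F_i-E_i$ is globally generated, so $M-\Gamma$ is semiample and big by (1).
Theorem \ref{thm:bhatt}\,(1), applied to a finite cover on which $\Gamma$ is Cartier, gives $H^n_p(Y^+,M^{-1}(\Gamma))=0$.

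By (2), the strict transform of $S_{R'}$ in $Y$ is finite and birational over $S_{R'}$, hence isomorphic to it.
The restriction of $\Gamma$ to it is $B_S+\sum c_iG_i$.
An integral closed subscheme of $Y^+$ whose image is this strict transform is an absolute integral closure $S^+$ of $S_R$.
By (3) we obtain a commutative diagram
\[
\xymatrix{
H^n_p(X_R,M^{-1})\ar[r]\ar[d] & H^n_p(Y^+,M^{-1}(\Gamma))=0\ar[d]\\
H^n_p(S_R,M^{-1})\ar[r] & H^n_p(S^+,M^{-1}(D)).
}
\]
Thus every $\sigma\in T^0(S_R,D;L)$ annihilates the image of the left vertical map.
That map is dual to the connecting map $H^0(S_R,L)\to H^1(X_R,L-S)$.
Hence the connecting map kills $\sigma$.
\end{proof}

\begin{lem}\label{lem:twist}
Assume that the coefficients of $B$ lie in $\Z_{(p)}$.
For every coefficient ring $R$ there is a globally generated line bundle $F$ on $X$ such that $H^0(X_R,F)\to H^0(S_R,F)$ is surjective and
\[
T^0(S_R,B_S;F)=H^0(S_R,F).
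\]
\end{lem}

\begin{proof}
Choose a divisor $H$ such that $Q:=H-(K_X+S+B)$ is ample, and choose $r$ with $rB$ integral.
For $l\equiv1\pmod r$ put $F:=H+(l-1)Q$.
The first two properties hold for $l\gg0$.

Let $\tau\colon T\to S$ be given by Lemma \ref{lem:cover} for $(S,B_S)$.
Then $Q$ induces an ample line bundle $Q_T$ on $T$.
With $M:=F|_S-K_S$ we have $\tau^*M(-\tau^*B_S)=Q_T^l$.
Take $t\in H^0(S_R,F)$ and a class $\xi\in H^n_p(S_R,M^{-1})$ that dies in $H^n_p(S^+,M^{-1}(B_S))$.
Then $\tau^*t$ is a section of $\omega_T\otimes Q_T^l$ on $T_R$, and $\tau^*\xi\in H^n_p(T_R,Q_T^{-l})$ dies on $T_R^+=S^+$.
For $l\gg0$, independent of $t$ and $\xi$, Theorem \ref{thm:bhatt}\,(2) gives
\[
0=\langle\tau^*t,\tau^*\xi\rangle=\deg(\tau)\langle t,\xi\rangle.
\]
Since $\deg(\tau)$ is a unit, the lemma follows.
\end{proof}

\subsection{Results from $p$-adic geometry}\label{ss:padic}
For a projective scheme $Y$ over $W$ or $\sO_C$, let $Y^\ad$ be the adic space of $Y_C$ with its \'etale topology.
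Specialization defines a morphism of ringed sites $\nu\colon(Y^\ad,\sO^+)\to(Y,\sO_Y)$.
For a vector bundle $E$ on $Y$ we put $E^+:=\nu^*E$.
Classes in $H^i(Y,E)$ and constructible sheaves on $Y_C$ are pulled back to $Y^\ad$ without change of notation.
The functor $\sF\mapsto\sF\otimes_\Z E^+$ is exact, since $\sO^+$ is torsion-free.
An $\sO_C$-module, or an element of one, is \emph{almost zero} if it is killed by $p^\varepsilon$ for all $\varepsilon>0$.
We use the following facts.
\begin{itemize}
\item[(P1)] The stalk of $\sO^+/p^a$ at a geometric point $\mathrm{Spa}(C',C'^+)$ is $C'^+/p^a$, where $C'$ is the completed algebraic closure of the residue field.
Hence $x\mapsto x^q$ is an isomorphism $\sO^+/p^{1/q}\to\sO^+/p$ for every power $q$ of $p$.
If $\pi$ is finite, then $\pi_*$ is exact, commutes with analytification and is computed fiberwise (\cite[Sections 2.6 and 3.7]{Hub96}).
Hence $\pi_*(\sF\otimes\sO^+)=\pi_*\sF\otimes\sO^+$ for every constructible $\Z/p^a$-sheaf $\sF$.
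\item[(P2)] If $Y_C$ is smooth, then $H^i_{\textup{\'et}}(Y_C,\Z/p^a)\otimes\sO_C\to H^i(Y^\ad,\sO^+/p^a)$ has almost zero kernel and cokernel (\cite[Theorem 5.1]{Sch13} and induction on $a$).
\item[(P3)] Let $Y$ be flat over $\sO_C$ and let $\sF$ be a constructible $\mathbb F_p$-sheaf on $Y_C$.
Then $R^j\nu_*(\sF\otimes\sO^+)$ is a quasi-coherent and almost coherent sheaf on $Y\otimes\sO_C/p$, and it is almost zero for $j>\dim Y_C$ (the theorem on $p$-adic nearby cycles in \cite{Zav21}; see also \cite[Section 3]{Bha20}).
\end{itemize}

Let $\pi\colon Z\to Y$ be a finite surjective morphism of normal integral flat projective $W$-schemes.
Since $Y_C$ is normal, the trace over the \'etale locus extends to a map
\[
\tr_\pi\colon\pi_*\Z/p^a\to\Z/p^a
\]
on $Y_C$.
On stalks it is the sum over the fiber, weighted by the local degrees.
By (P1) it induces an $\sO^+$-linear map $\pi_*(\sO^+/p^a)\to\sO^+/p^a$, also denoted by $\tr_\pi$.
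The values of the field trace $\pi_*\sO_Z\to\sO_Y$ are given by the same weighted sum, so the two traces are compatible.

\section{Stable sections over the Witt vectors}

This section contains the proof of Theorem \ref{intro:stable}.
A vanishing theorem shows that classes of middle degree with ample coefficients are almost traces from every finite cover.
We then turn a section of an adjoint bundle into such a class, at the cost of a factor $p^{\theta_d}$.

\subsection{A vanishing theorem for constructible sheaves}

\begin{prop}\label{prop:van}
Let $Y$ be a projective $W$-scheme with an ample line bundle $\sA$.
Let $\sF$ be a constructible $\Z/p^a$-sheaf on $Y_C$ that is supported on a closed subset of dimension at most $e$.
Then $H^i(Y^\ad,\sF\otimes\sA^+)$ is almost zero for $i>e$.
\end{prop}

\begin{proof}
By d\'evissage we may assume $a=1$.
By (P1) we may replace $Y$ by the closure in $Y_{\sO_C}$ of the given closed subset.
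Then the sheaves $\sG^j:=R^j\nu_*(\sF\otimes\sO^+)$ are almost coherent by (P3), and they are almost zero for $j>e$.

Fix a rational $\varepsilon>0$.
For $q\gg0$, the groups $H^l(\sG^j\otimes\sA^q)$ with $l>0$ are killed by $p^\varepsilon$.
This follows from the usual proof of Serre vanishing on projective space by descending induction on $l$.
Indeed, for every $\varepsilon'>0$, a quasi-coherent almost coherent sheaf receives a map from a finite sum of twists of $\sO$ whose cokernel is killed by $p^{\varepsilon'}$ and whose kernel is again almost coherent.
By the Leray spectral sequence, $H^i(Y^\ad,\sF\otimes(\sA^q)^+)$ is killed by $p^{(e+2)\varepsilon}$ for $i>e$ and $q\gg0$.

Take $q$ to be a power of $p$.
By (P1), the $q$-th power map gives an isomorphism
\[
\sF\otimes\sA^+/p^{1/q}\simeq\sF\otimes(\sA^q)^+
\]
that is semilinear with respect to $x\mapsto x^q$.
Hence the $i$-th cohomology of the left hand side is killed by $p^{(e+2)\varepsilon/q}$.
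The sheaf $\sF\otimes\sA^+$ has a filtration with $q$ graded pieces, each isomorphic to the left hand side.
Therefore $H^i(Y^\ad,\sF\otimes\sA^+)$ is killed by $p^{(e+2)\varepsilon}$.
As $\varepsilon$ is arbitrary, we are done.
\end{proof}

\begin{cor}\label{cor:surj}
Let $\pi\colon Z\to Y$ be a finite surjective morphism of normal integral flat projective $W$-schemes of relative dimension $d$, and let $\sA$ be an ample line bundle on $Y$.
Then the cokernel of
\[
\tr_\pi\colon H^d(Z^\ad,\sA^+/p^a)\to H^d(Y^\ad,\sA^+/p^a)
\]
is almost zero.
\end{cor}

\begin{proof}
Let $\sF_1$ and $\sF_2$ be the kernel and the cokernel of $\pi_*\Z/p^a\to\Z/p^a$.
The sheaf $\sF_2$ is supported on the branch locus, which has dimension less than $d$.
By Proposition \ref{prop:van}, both $H^{d+1}(Y^\ad,\sF_1\otimes\sA^+)$ and $H^d(Y^\ad,\sF_2\otimes\sA^+)$ are almost zero.
The assertion follows from the two long exact sequences.
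\end{proof}

\subsection{The Hodge--Tate class}\label{ss:HT}
The next proposition is the place where the base has to be unramified.

\begin{prop}\label{prop:HT}
Let $T$ be a connected smooth projective $W$-scheme of relative dimension $d$, and let $a\geq1$.
Then there is a class $f\in H^d(T^\ad,(\omega_T^{-1})^+/p^a)$ with the following property.
If $x\in H^d(T,\omega_T)$ and $p^\gamma f\cup x\in H^{2d}(T^\ad,\sO^+/p^a)$ is almost zero, then
\[
v(\Tr x)\geq a-\theta_d-\gamma.
\]
\end{prop}

\begin{proof}
Choose an ample line bundle $H$ on $T$, let $\delta$ be its degree on the fibers, and fix an integer $b\geq a+v(\delta)$.

By (P1), the stalks of $\sO^+/p$ are flat and relatively perfect over $\sO_C/p$.
Hence the cotangent complex $\mathbb L_{\sO^+/\sO_C}$ vanishes modulo $p$ (see \cite[Proposition 5.13]{Sch12}).
Let $\overline W$ be the integral closure of $W$ in $C$.
The complex $\mathbb L_{\sO_C/W}\otimes^L\Z/p^b$ is the $p^b$-torsion of $\Omega_{\overline W/W}$, placed in degree $-1$.
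By Fontaine's theorem \cite[Th\'eor\`eme 1]{Fon82}, this module is free of rank one over $\sO_C/p^b$, and $\dlog\zeta_{p^b}$ is $\zeta_p-1$ times a generator.
Using this generator and the transitivity triangle, we obtain a map
\[
(\Omega^1_T)^+\to\mathbb L_{\sO^+/W}\to\mathbb L_{\sO^+/W}\otimes^L\Z/p^b\simeq(\sO^+/p^b)[1].
\]
It is a class $\kappa\in H^1(T^\ad,\Theta^+/p^b)$, where $\Theta$ is the tangent bundle of $T$.

Consider the functorial map $\dlog\colon(\sO^+)^\times\to\mathbb L_{\sO^+/W}$.
Its composite with reduction modulo $p^b$ factors through the Kummer map
\[
(\sO^+)^\times\to(\sO^+)^\times\otimes^L\Z/p^b=\mu_{p^b}[1],
\]
and the resulting map $\mu_{p^b}\to\sO^+/p^b$ sends $\zeta_{p^b}$ to $\zeta_p-1$.
Apply this to the class of $H$.
We find that the contraction of $\kappa$ with $c_1(H)\in H^1(T,\Omega^1_T)$ is
\[
\pm(\zeta_p-1)\,c_1^{\textup{\'et}}(H)\in H^2(T^\ad,\sO^+/p^b),
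\]
where the Tate twist is trivialized by $\zeta_{p^b}$.

Let $f_b$ be the image of $\kappa^{\cup d}$ under $\Theta^{\otimes d}\to\bigwedge^d\Theta=\omega_T^{-1}$.
The pairing of $\bigwedge^d\Theta$ with $\omega_T$ is a determinant.
Since $\kappa$ has odd degree, a permutation of the tensor factors acts on $\kappa^{\cup d}$ by its sign.
Thus the $d!$ terms of the determinant contribute equally, and
\[
f_b\cup c_1(H)^d=\pm d!\,(\zeta_p-1)^d\,c_1^{\textup{\'et}}(H)^d.
\]
Let $u\in H^d(T,\omega_T)$ be the generator with $\Tr u=1$, and let $[\mathrm{pt}]$ be the \'etale class of a point.
We have $c_1(H)^d=\pm\delta u$ and $c_1^{\textup{\'et}}(H)^d=\delta[\mathrm{pt}]$.
So there is $\varpi\in\sO_C$ with $v(\varpi)=\theta_d$ such that $\delta$ kills $f_b\cup u-\varpi[\mathrm{pt}]$.

By (P2), $H^{2d}(T^\ad,\sO^+/p^b)$ is almost isomorphic to $(\sO_C/p^b)[\mathrm{pt}]$.
Since $b-v(\delta)\geq a$, an element killed by $\delta$ has almost zero image in $H^{2d}(T^\ad,\sO^+/p^a)$.
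Let $f$ be the reduction of $f_b$ modulo $p^a$.
Then $f\cup x-\Tr(x)\varpi[\mathrm{pt}]$ is almost zero for every $x$.
The assertion follows from (P2) modulo $p^a$.
\end{proof}

\subsection{Stability of a section along its own divisor}

\begin{thm}[Theorem \ref{intro:stable}]\label{thm:stable}
Let $(S,B)$ be a log smooth pair over $W$ of relative dimension $d$ with $\lfloor B\rfloor=0$, let $0\neq h\in H^0(S,L)$, and let $0\leq c\leq1$.
Put $D:=B+c\dv(h)$.
Assume that $c$ and the coefficients of $B$ lie in $\Z_{(p)}$ and that $L-(K_S+D)$ is ample.
Then $p^{\lfloor\theta_d+\gamma\rfloor}h\in T^0(S,D+\gamma\dv(p);L)$ for every rational $\gamma\geq0$.
\end{thm}

\begin{proof}
Put $M:=L-K_S$ and let $\tau\colon T\to S$ be as in Lemma \ref{lem:cover}.
Choose $r$ prime to $p$ with $rc\in\Z$.
Let $\rho\colon Y\to T$ be the normalization in the field generated by $r$-th roots of local equations of $\dv(h)$ on a finite open cover of $S$.
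The degree of $Y\to S$ is prime to $p$, and $D$ is Cartier on $Y$.
The line bundle $\sA:=M(-D)$ on $Y$ is ample.
By Lemma \ref{lem:cover} and the inequality $c\leq1$, the pullback of $h$ is a section
\[
\sigma\in H^0(Y,\rho^*\omega_T\otimes\sA).
\]

Take $\xi\in H^{d+1}_p(S,M^{-1})$ that dies in $H^{d+1}_p(S^+,M^{-1}(D+\gamma\dv(p)))$.
By \eqref{eq:top} we can write $\xi=\xi_0\otimes p^{-a}$ with $\xi_0\in H^d(S,M^{-1})$, and then $\langle h,\xi\rangle=p^{-a}\Tr(h\xi_0)$.
Let $\xi_Y\in H^d(Y,\sA^{-1})$ be the image of $\xi_0$.
There is a finite cover $\pi\colon Z\to Y$, with $Z$ normal and integral and $p^\gamma\in H^0(Z,\sO_Z)$, such that $p^\gamma\pi^*\xi_Y\otimes p^{-a}=0$.
After replacing $(\xi_0,a)$ by $(p^l\xi_0,a+l)$ for $l\gg0$, we have
\[
p^\gamma\pi^*\xi_Y\in p^aH^d(Z,\sA^{-1}).
\]
On each component of $Z_C$ the function $p^\gamma$ is a constant of valuation $\gamma$.
Hence the image of $\pi^*\xi_Y$ in $H^d(Z^\ad,(\sA^{-1})^+/p^a)$ is killed by the scalar $p^\gamma\in\sO_C$.

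Let $f$ be the class of Proposition \ref{prop:HT} for $T$ and $a$, and put
\[
\beta:=\sigma\cdot\rho^*f\in H^d(Y^\ad,\sA^+/p^a).
\]
For every $\varepsilon>0$, Corollary \ref{cor:surj} gives a class $\beta'$ on $Z^\ad$ with $\tr_\pi(\beta')=p^\varepsilon\beta$.
By the projection formula,
\[
p^{\gamma+\varepsilon}\beta\cup\xi_Y=\tr_\pi(\beta'\cup p^\gamma\pi^*\xi_Y)=0.
\]
Let $x:=\tau^*(h\xi_0)\in H^d(T,\omega_T)$.
We have $\sigma\xi_Y=\rho^*x$, so $\beta\cup\xi_Y=\rho^*(f\cup x)$.
Applying $\tr_\rho$ and dividing by the unit $\deg(\rho)$, we see that $p^\gamma f\cup x$ is almost zero.
Proposition \ref{prop:HT} now gives
\[
v(\Tr(h\xi_0))=v(\Tr x)\geq a-\theta_d-\gamma.
\]
Since $\Tr(h\xi_0)\in W$, its valuation is at least $a-\lfloor\theta_d+\gamma\rfloor$.
This means that $\langle p^{\lfloor\theta_d+\gamma\rfloor}h,\xi\rangle=0$.
\end{proof}

\section{Proof of Theorem \ref{intro:ext} and its applications}

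To apply Theorem \ref{thm:stable}, we need a linear system on $X$ whose base ideal on $S$ is a multiple of $\dv(h)$ up to a small vertical part.
We construct it in the following setting.

\begin{assump}\label{assump}
$(X,S+B)$ is a log smooth pair over $W$, where $S$ is a prime divisor and $\lfloor B\rfloor=0$.
The number $0<c<1$ and the coefficients of $B$ lie in $\Z_{(p)}$.
The line bundle $L$ is such that
\[
A:=(1-c)L-(K_X+S+B)
\]
is ample, and $h\in H^0(S,L)$ is non-zero.
\end{assump}

\begin{defn}\label{def:adm}
A rational number $\alpha\geq0$ is \emph{admissible} if there are a coefficient ring $R$, an integer $N\geq1$, a line bundle $F$ on $X$ and a submodule of $H^0(X_R,NL+F)$ with base ideal $\mathfrak b$ such that
\begin{enumerate}
\item $A-\frac cNF$ is ample, and
\item $\mathfrak b\cdot\sO_{S_R}$ is the ideal of the Cartier divisor $N(\dv(h)+\alpha\dv(p))$.
\end{enumerate}
\end{defn}

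\begin{prop}\label{prop:contract}
Under Assumption \ref{assump}, if $\alpha$ is admissible, then so is $c\alpha$.
\end{prop}

\begin{proof}
Take $R,N,F,\mathfrak b$ as in Definition \ref{def:adm}.
After enlarging $R$, we may assume that it contains an element $\varpi$ of valuation $c\alpha$.
Let $F'$ be the line bundle given by Lemma \ref{lem:twist} for this $R$.
We claim that for every $j\geq0$, every element of
\[
(\varpi h)^j\cdot H^0(S_R,F')\subset H^0(S_R,jL+F')
\]
extends to $X_R$.

For $j=0$ this holds by the choice of $F'$.
Assume it for $j$, and let $\mathfrak b_j$ be the base ideal of the module of all such extensions.
Since $F'$ is globally generated, $\mathfrak b_j\cdot\sO_{S_R}$ is the ideal of $j\dv(\varpi h)$.
We apply Proposition \ref{prop:lift}, with $R'=R$, to the line bundle $(j+1)L+F'$, the ideal $\mathfrak b$ with coefficient $c/N$, and the ideal $\mathfrak b_j$ with coefficient $1$.
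The divisor in condition (1) of that proposition is
\[
(j+1)L+F'-(K_X+S+B)-\frac cN(NL+F)-(jL+F')=A-\frac cNF,
\]
which is ample.
For condition (3), we have
\[
B_S+c\dv(h)+c\alpha\dv(p)+j\dv(\varpi h)\leq B_S+(j+1)\dv(\varpi h).
\]
Hence every element of
\[
T^0(S_R,B_S+(j+1)\dv(\varpi h);(j+1)L+F')
\]
extends.
By \eqref{eq:mult} and the choice of $F'$, this module contains $(\varpi h)^{j+1}H^0(S_R,F')$.
The claim is proved.

Since $F'$ does not depend on $j$, the divisor $A-\frac cjF'$ is ample for $j\gg0$.
Then $R,j,F',\mathfrak b_j$ show that $c\alpha$ is admissible.
\end{proof}

\begin{thm}[Theorem \ref{intro:ext}]\label{thm:ext}
Let $(X,S+B)$ be a log smooth pair over $W$ of relative dimension $n$, where $S$ is a prime divisor and $\lfloor B\rfloor=0$.
Let $L$ be a line bundle such that $\frac1mL-(K_X+S+B)$ is ample for some rational $m\geq1$.
Then the torsion submodule of the cokernel of
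\[
H^0(X,L)\to H^0(S,L)
\]
is killed by $p^{\lfloor\theta_{n-1}\rfloor}$.
If $p>n$, then the cokernel is torsion-free.
\end{thm}

\begin{proof}
Take a non-zero $h\in H^0(S,L)$, a section $g\in H^0(X,L)$ and an integer $\alpha_0\geq0$ with $g|_S=p^{\alpha_0}h$.
Ampleness is an open condition.
So, after moving the coefficients of $B$ slightly, we can choose $c$ close to $1-\frac1m$ such that Assumption \ref{assump} holds.

The section $g$, with $R=W$, $N=1$ and $F=\sO_X$, shows that $\alpha_0$ is admissible.
By Proposition \ref{prop:contract}, so is $c^j\alpha_0$ for every $j$.
We can therefore choose an admissible $\alpha$ such that $\gamma:=c\alpha$ satisfies $\lfloor\theta_{n-1}+\gamma\rfloor=\lfloor\theta_{n-1}\rfloor$.
Apply Proposition \ref{prop:lift} to the corresponding ideal $\mathfrak b$ with coefficient $c/N$, taking $W$ as the smaller coefficient ring.
It shows that every element of
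\[
T^0(S,B_S+c\dv(h)+\gamma\dv(p);L)
\]
extends to $X$.
The divisor $L|_S-(K_S+B_S+c\dv(h))\sim_\Q A|_S$ is ample.
Hence this module contains $p^{\lfloor\theta_{n-1}\rfloor}h$ by Theorem \ref{thm:stable}.
Finally, $\theta_{n-1}=\frac{n-1}{p-1}<1$ if $p>n$.
\end{proof}

\begin{cor}\label{cor:takayama}
Let $X$ be a connected smooth projective $W$-scheme of relative dimension $n<p$, and let $S$ be a prime divisor that is smooth over $W$.
Let $A$ be an ample $\Q$-divisor and let $m$ be a positive integer with $mA$ integral.
Assume that $A$ is integral, or that $S_\eta$ is not contained in the stable base locus of $(K_X+S+A)|_{X_\eta}$.
Then
\[
H^0(X,m(K_X+S+A))\to H^0(S,m(K_S+A|_S))
\]
is surjective.
\end{cor}

\begin{proof}
The corresponding map on the generic fiber is surjective, by \cite[Theorem 4.1]{Tak06} in the first case and by the lifting theorem of Hacon and McKernan with empty boundary (see \cite[Theorem 3.4]{CL12}) in the second.
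So the cokernel is a torsion module, and it vanishes by Theorem \ref{thm:ext}.
\end{proof}

\section{Proof of Theorem \ref{intro:inv} and its applications}

We now pass from horizontal divisors to the closed fiber.
Sections lift from the closed fiber when $H^1$ is torsion-free.
This holds after a large twist along the boundary, and we remove the twist one prime divisor at a time.

\begin{thm}[Theorem \ref{intro:inv}]\label{thm:inv}
Let $V$ be the spectrum of a discrete valuation ring of characteristic $(0,p)$ with uniformizer $p$.
Let $(X,\Delta)$ be a log smooth pair over $V$ of relative dimension $n<p$ such that $\lfloor\Delta\rfloor$ supports an effective ample divisor.
Let $m\geq1$ be an integer, let $N$ be a nef line bundle, and put $L:=mK_X+\lfloor m\Delta\rfloor+N$.
Then $H^1(X,L)$ is torsion-free, and $H^0(X,L)\to H^0(X_s,L)$ is surjective.
\end{thm}

\begin{proof}
The second assertion follows from the first.
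Let $k$ be an algebraic closure of the residue field.
By the theory of Cohen rings there is a faithfully flat morphism $\Spec W\to V$.
So we may assume that $V=\Spec W$ and that $X$ is connected.
Replacing $\Delta$ by $\frac1m\lfloor m\Delta\rfloor$ does not change $\lfloor\Delta\rfloor$, so we may also assume that $L=m(K_X+\Delta)+N$.

Let $S_1,\dots,S_r$ be the components of $\lfloor\Delta\rfloor$.
Choose an ample integral divisor $H_0=\sum a_iS_i$ with all $a_i>0$ and $H^1(X,L+H_0)=0$.
Put $H:=\sum(a_i+\varepsilon_i)S_i$ for small general rational numbers $\varepsilon_i>0$.
Then $H$ is ample and $\lfloor H\rfloor=H_0$.
Moreover, for each $t\in(0,1]$, at most one coefficient of $tH$ is an integer.
As $t$ decreases from $1$ to $0$, the divisor $\lfloor tH\rfloor$ therefore decreases from $H_0$ to $0$, by one prime divisor at each step.

Consider such a step.
Then $t>0$ is rational and there is exactly one component $S$ whose coefficient in $tH$ is an integer.
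The divisor $P:=\lfloor tH\rfloor$ is replaced by $P-S$.
Put
\[
B:=\Delta-S-\frac1m\{tH\}.
\]
The coefficient of $S$ in $B$ is zero, and that of every other $S_i$ lies in $(0,1)$.
Hence $(X,S+B)$ is a log smooth pair with $\lfloor B\rfloor=0$.
Furthermore,
\[
\frac1m(L+P)-(K_X+S+B)=\frac1m(N+tH)
\]
is ample.
By Theorem \ref{thm:ext}, the cokernel $Q$ of $H^0(X,L+P)\to H^0(S,L+P)$ is torsion-free.
The exact sequence
\[
0\to Q\to H^1(X,L+P-S)\to H^1(X,L+P)
\]
shows that $H^1(X,L+P-S)$ is torsion-free if $H^1(X,L+P)$ is.
Starting from $P=H_0$, we conclude that $H^1(X,L)$ is torsion-free.
\end{proof}

For a pair $(X,\Delta)$ we write $R(X,\Delta):=\bigoplus_{m\geq0}H^0(X,mK_X+\lfloor m\Delta\rfloor)$.

\begin{cor}\label{cor:ring}
Let $(X,\Delta)$ be as in Theorem \ref{thm:inv}, with $V=\Spec W$.
Then
\[
R(X,\Delta)\otimes_Wk=R(X_s,\Delta_s).
\]
In particular, the two fibers have the same logarithmic Kodaira dimension and the same volume.
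The $W$-algebra $R(X,\Delta)$ is finitely generated if and only if the $k$-algebra $R(X_s,\Delta_s)$ is.
In that case $\Proj R(X,\Delta)$ is flat over $W$, and its closed fiber is the normal scheme $\Proj R(X_s,\Delta_s)$.
\end{cor}

\begin{proof}
The equality is Theorem \ref{thm:inv}.
Each graded piece of $R(X,\Delta)$ is a finite free $W$-module.
By Nakayama's lemma, lifts of homogeneous generators of $R(X_s,\Delta_s)$ therefore generate $R(X,\Delta)$.
The remaining assertions follow, since the section ring of a $\Q$-divisor on a normal projective variety is normal.
\end{proof}

\begin{cor}\label{cor:base}
Let $Z$ be a connected smooth scheme of finite type over $\Z[1/n!]$.
Let $(X,\Delta)$ be a log smooth pair over $Z$ of relative dimension $n$ such that $\lfloor\Delta\rfloor$ supports an effective relatively ample divisor.
Then for every $m\geq1$, the number $h^0(X_z,mK_{X_z}+\lfloor m\Delta_z\rfloor)$ is independent of $z\in Z$.
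\end{cor}

\begin{proof}
By semicontinuity, the locus $U\subset Z$ where this number is minimal is open and dense.
Let $z$ be a closed point, and let $k$ be an algebraic closure of its residue field, which has characteristic $p>n$.
Since $Z$ is smooth, the lifts of $\Spec k\to Z$ to $\Spec W$ form a non-empty open subset of $Z(W[1/p])$ for the $p$-adic topology.
So there is a lift that sends the generic point into $U$.
Theorem \ref{thm:inv}, applied to the pullback of $(X,\Delta)$ along this lift, gives $z\in U$.
Thus $U$ contains every closed point, and $U=Z$.
\end{proof}

\begin{thebibliography}{HMX18}

\bibitem[BP12]{BP12} B. Berndtsson and M. P\u{a}un, \emph{Quantitative extensions of pluricanonical forms and closed positive currents}, Nagoya Math. J. \textbf{205} (2012).

\bibitem[BBS21]{BBS21} F. Bernasconi, I. Brivio and L. Stigant, \emph{Abundance theorem for threefolds in mixed characteristic}, arXiv:2111.08970.

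\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+23]{BMP23} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023).

\bibitem[BMP+24]{BMP24} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Test ideals in mixed characteristic: a unified theory up to perturbation}, with an appendix by R. Datta, arXiv:2401.00615.

\bibitem[BMS18]{BMS18} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[Bri20]{Bri20} I. Brivio, \emph{Invariance of plurigenera fails in positive and mixed characteristic}, arXiv:2011.10226.

\bibitem[Bri22]{Bri22} I. Brivio, \emph{Invariance of plurigenera and good minimal models}, arXiv:2207.08107.

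\bibitem[CL12]{CL12} P. Cascini and V. Lazi\'c, \emph{New outlook on the minimal model program, I}, Duke Math. J. \textbf{161} (2012).

\bibitem[DI87]{DI87} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[EH21]{EH21} A. Egbert and C. D. Hacon, \emph{Invariance of certain plurigenera for surfaces in mixed characteristics}, Nagoya Math. J. \textbf{243} (2021).

\bibitem[EV92]{EV92} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[Fon82]{Fon82} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. \textbf{65} (1982).

\bibitem[HM10]{HM10} C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type II}, J. Amer. Math. Soc. \textbf{23} (2010).

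\bibitem[HMX18]{HMX18} C. D. Hacon, J. McKernan and C. Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[HW23]{HW23} C. D. Hacon and J. Witaszek, \emph{On the relative minimal model program for fourfolds in positive and mixed characteristic}, Forum Math. Pi \textbf{11} (2023).

\bibitem[Har98]{Har98} N. Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Hub96]{Hub96} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[KU85]{KU85} T. Katsura and K. Ueno, \emph{On elliptic surfaces in characteristic $p$}, Math. Ann. \textbf{272} (1985).

\bibitem[Kol22]{Kol22} J. Koll\'ar, \emph{Families of stable 3-folds in positive characteristic}, arXiv:2206.02674.

\bibitem[P\u{a}u07]{Pau07} M. P\u{a}un, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

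\bibitem[Sch12]{Sch12} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[Sch13]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[Siu02]{Siu02} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex Geometry, Springer, 2002.

\bibitem[Suh08]{Suh08} J. Suh, \emph{Plurigenera of general type surfaces in mixed characteristic}, Compos. Math. \textbf{144} (2008).

\bibitem[TY23]{TY23} T. Takamatsu and S. Yoshikawa, \emph{Minimal model program for semi-stable threefolds in mixed characteristic}, J. Algebraic Geom. \textbf{32} (2023).

\bibitem[Tak06]{Tak06} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006).

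\bibitem[Yos26]{Yos26} S. Yoshikawa, \emph{Perfectoid splitting and global $+$-regularity for smooth hypersurfaces}, arXiv:2604.27270.

\bibitem[Zav21]{Zav21} B. Zavyalov, \emph{Almost coherent modules and almost coherent sheaves}, arXiv:2110.10773.

\end{thebibliography}

\end{document}
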